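# Bergman polynomials on arbitrary domains: ratio asymptotics and a geometric criterion for Carleman's formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Bergman polynomials of every bounded plane domain have ratio asymptotics in the whole exterior, that their zeros do not accumulate there, and that $|p_n|^2dA$ converges to the equilibrium measure. No boundary regularity is assumed. Under a logarithmic thickness condition of Szegő type, we then prove that Carleman's strong asymptotic formula holds if and only if the boundary is asymptotically flat with respect to harmonic measure. The formula therefore holds for all rectifiable quasidisks and for all piecewise analytic Jordan domains, cusps included. It fails for the von Koch snowflake. For the cusp $|y|<\exp(-x^{-\alpha})$ it holds exactly when $\alpha<1/2$.

## 1. Introduction

Let $G\subset\mathbb C$ be a bounded domain, that is, a nonempty bounded connected open set. Its Bergman polynomials $p_n(z)=\lambda_nz^n+\cdots$, $\lambda_n>0$, are orthonormal with respect to area measure $dA$ on $G$.

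Let $\Omega$ be the component of $\widehat{\mathbb C}\setminus\overline G$ containing $\infty$, and put $K=\mathbb C\setminus\Omega$ and $\Gamma=\partial\Omega$. Let $\Phi(z)=\gamma z+\cdots$, $\gamma>0$, map $\Omega$ conformally onto $\Delta=\{|w|>1\}\cup\{\infty\}$, and let $\psi=\Phi^{-1}$. We write $m$ for normalized length on the unit circle $\mathbb T$. The equilibrium measure $\omega$ of $K$ is the image of $m$ under the radial limits of $\psi$. Open disks are written $B(z,s)$.

The central statement of the theory is *Carleman's formula*
$$
p_n(z)=\sqrt{\frac{n+1}{\pi}}\;\Phi(z)^n\Phi'(z)\,(1+o(1))\qquad\text{locally uniformly in }\Omega. \tag{C}
$$
At $z=\infty$ it says that
$$
W_n:=\frac{n+1}{\pi}\,\frac{\gamma^{2n+2}}{\lambda_n^2}\longrightarrow1 .
$$

### Previous results

Carleman [Ca] proved (C) for analytic Jordan curves, and Suetin [Su] for Hölder smooth ones. Stylianopoulos [St] proved it for piecewise analytic curves without cusps, with $1-W_n=O(1/n)$. Miña-Díaz [MD] showed that this rate is sharp. Miña-Díaz and Wennman [MW] continued the formula across the boundary for special corners.

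For quasicircles, $1-W_n$ is comparable to the squared norm $\varepsilon_n$ of the $n$th column of the Grunsky matrix [St, BS]. Beckermann and Stylianopoulos [BS] proved (C), with a rate, for quasicircles with $\varepsilon_n=O(n^{-\beta})$, $\beta>0$. Weighted versions are due to Suetin [Su], Hedenmalm and Wennman [HW], and Hübner [Hü]. The last of these allows $C^{1,\alpha}$ boundaries and Hölder weights.

To my knowledge, ratio asymptotics for the Bergman polynomials of a domain have been obtained only as a by-product of such estimates. In [St] the belief is expressed that they hold under much weaker assumptions. Simanek [Si1] proved them along a sequence of density one for regular measures on the disk, and noted that his method does not give this on general regions.

### New results

For a positive continuous function $v$ on $\overline G$, let $S_v$ be the outer function in $\Delta$ with $|S_v|^2=v\circ\psi$ a.e. on $\mathbb T$ and $S_v(\infty)>0$.

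**Theorem 1.** *Let $G$ be any bounded domain. Let $\mu$ be area measure on $G$ or, more generally, any finite positive measure on $\overline G$ such that*
$$
\max_E|P|\le C_E\|P\|_{L^2(\mu)}\quad\text{for all compact }E\subset G\text{ and all polynomials }P. \tag{1.1}
$$
*Then the orthonormal polynomials $p_n=p_n(\cdot\,;\mu)$ have the following properties.*

(a) *$|p_n|^2d\mu\to\omega$ in the weak-star sense.*

(b) *Each compact subset of $\Omega$ is free of zeros of $p_n$ for large $n$, and $p_{n-1}/p_n\to1/\Phi$ locally uniformly in $\Omega$. In particular, $\lambda_{n+1}/\lambda_n\to\gamma$.*

(c) *For every positive continuous $v$ on $\overline G$, we have $p_n(\cdot\,;v\mu)/p_n(\cdot\,;\mu)\to1/(S_v\circ\Phi)$ locally uniformly in $\Omega$.*

Write $\psi(w)=\sum_{k\ge-1}b_kw^{-k}$. Divide the expansion $zp_n=\sum_k\langle zp_n,p_{n-k}\rangle p_{n-k}$ by $p_n$ and compare Laurent coefficients. Part (b) gives $\langle zp_n,p_{n-k}\rangle\to b_k$ for every $k\geq -1$. So the Bergman shift of every bounded domain is asymptotically Toeplitz with symbol $\psi$; compare [SS, Si2].

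From now on, except in Section 2, $\mu$ is area measure.

**Theorem 2.** *For every bounded domain there are functions $D_n$ in the closed unit ball of $H^2(\Delta)$, with $D_n(\infty)=\sqrt{W_n}$, such that*
$$
p_n(z)\,D_n(\Phi(z))=\sqrt{\frac{n+1}{\pi}}\;\Phi(z)^n\Phi'(z)\,(1+o(1))\qquad\text{locally uniformly in }\Omega .
$$
*Consequently* (C) *holds if and only if $W_n\to1$.*

To decide when this happens, we introduce two geometric quantities. The first is the *roundness* of $G$ as seen from $\psi(w)$:
$$
\kappa(w)=\frac{(|w|^2-1)^2|\psi'(w)|^2}{\pi}\int_G\frac{dA(z)}{|z-\psi(w)|^4}.
$$
This is the ratio $\text{area}/(\pi\cdot\text{capacity}^2)$ for the image of $G$ under $z\mapsto1/(z-\psi(w))$. By the area theorem, $\kappa\le1$. We call $G$ **flat** if
$$
\int_{\mathbb T}\kappa(rt)\,dm(t)\to1\qquad(r\downarrow1).
$$
Informally, a flat domain looks like a half-plane from most exterior points close to it (see Lemma 5.1).

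The second quantity is the *thickness* of $G$ at $\zeta\in\Gamma$:
$$
\tau(\zeta)=\inf_{0<s\le1}\frac{\operatorname{area}(G\cap B(\zeta,s))}{\pi s^2}.
$$
Our Szegő condition is
$$
\int_\Gamma\log\tau\,d\omega>-\infty. \tag{S}
$$
It holds for every John domain, and so for every quasidisk, because then $\inf\tau>0$.

**Theorem 3.** *Let $G$ be a bounded domain.*

(a) *If* (C) *holds, then $G$ is flat.*

(b) *If* (S) *holds, then $\inf_nW_n>0$, and $|p_n/\Phi^n|\asymp\sqrt n$ on each compact subset of $\Omega$ for large $n$.*

(c) *If* (S) *holds, then* (C) *holds if and only if $G$ is flat.*

**Theorem 4.**

(a) *Formula* (C) *holds for every Jordan domain with rectifiable boundary that satisfies* (S). *This includes all rectifiable quasidisks, hence all Lipschitz Jordan domains. It also includes all piecewise analytic Jordan domains, with or without cusps.*

(b) *For the von Koch snowflake, $\inf W_n>0$ but* (C) *fails.*

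(c) *For $\alpha>0$ let $G_\alpha=\{x+iy:0<x<1,\ |y|<\exp(-x^{-\alpha})\}$. If $\alpha<1/2$, then* (C) *holds. If $\alpha\ge1/2$, then $W_n=O(n^{-c})$ for some $c>0$, and* (C) *fails.*

Thus (C) can fail for a rectifiable, piecewise $C^\infty$ Jordan curve. Whenever (C) holds, Theorem 1(c) gives the corresponding strong asymptotics for every positive continuous weight.

We obtain no rates of convergence. Condition (S) cannot be omitted from Theorem 3, and it is sharp in the family $G_\alpha$. We do not claim that it is necessary for (C) in general.

## 2. Proof of Theorem 1

Assume $0\in G$, and let $\mathcal R$ be the algebra of polynomials in $1/z$. We use two classical theorems about a compact set $X\subset\mathbb C$ with connected complement [Ga, Chapters II and VI].

* **Walsh–Lebesgue.** Real parts of polynomials are uniformly dense in $C_{\mathbb R}(\partial X)$.
* **Farrell–Rubel–Shields.** Every bounded holomorphic function on the interior of $X$ is the pointwise limit there of polynomials that are uniformly bounded on $X$.

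Since $G$ is connected, both apply to the image of $\widehat{\mathbb C}\setminus G$ under $1/z$. Also, $\Omega$ is a component of the interior of $\widehat{\mathbb C}\setminus G$. We obtain:

**(A1)** $\omega$ is the only probability measure $\nu$ on $\partial G$ with $\int R\,d\nu=R(\infty)$ for all $R\in\mathcal R$.

**(A2)** The functions $R\circ\psi$, $R\in\mathcal R$, are weak-star dense in $H^\infty(\Delta)$.

**Step 1: multiplying $p_n$ by $R\in\mathcal R$.** By (1.1), $\sum_n|p_n|^2\le C_E^2$ on $E$. Hence $p_n\to0$ locally uniformly in $G$.

Fix a closed disk $B_0\subset G$ centred at $0$. Fix a continuous function $\chi$ that vanishes near $0$ and equals $1$ outside $B_0$. Write $Rp_n=Q_n+T_n$, where $Q_n$ is a polynomial and $T_n$ is the principal part at $0$. The boundedly many coefficients of $T_n$ tend to $0$. So $Q_n\to0$ on $\partial B_0$, and hence on $B_0$. Therefore
$$
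\chi Rp_n-Q_n=\chi T_n-(1-\chi)Q_n\to0\quad\text{uniformly on }\overline G. \tag{2.1}
$$

The measure $v\mu$ also satisfies (1.1). Let $\tilde p_n=\tilde\lambda_nz^n+\cdots$ be its orthonormal polynomials. Fix $k\in\{0,1\}$ and put $\ell_n=\tilde\lambda_{n-k}/\lambda_n$. Apply (2.1) to $R\tilde p_{n-k}$ and to $z^{-k}Rp_n$. Orthogonality gives
$$
\begin{aligned}
\int\chi R\,z^k\,\tilde p_{n-k}\,\overline{p_n}\,d\mu&=R(\infty)\,\ell_n+o(1),\\
\int\chi R\,z^{-k}\,p_n\,\overline{\tilde p_{n-k}}\,v\,d\mu&=R(\infty)/\ell_n+o(1).
\end{aligned} \tag{2.2}
$$

**Step 2: proof of (a).** Any weak-star limit $\nu$ of $|p_n|^2d\mu$ is a probability measure on $\partial G$, since $p_n\to0$ locally uniformly in $G$. By (2.2) with $v=1$ and $k=0$, we have $\int R\,d\nu=R(\infty)$. Hence $\nu=\omega$ by (A1).

**Step 3: mixed products.** Taking $R=1$ in (2.2) shows that $\ell_n$ and $1/\ell_n$ are bounded. Consider any subsequence along which $\ell_n\to\ell\in(0,\infty)$ and $\tilde p_{n-k}\overline{p_n}\,d\mu\to\sigma$.

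By Cauchy–Schwarz and part (a) for both measures, $|\int\phi\,d\sigma|\le C\int|\phi|\,d\omega$ for continuous $\phi$. So $\sigma=u\omega$ with $u\in L^\infty(\omega)$. On $\mathbb T$ put
$$
U=u\circ\psi,\qquad V=v\circ\psi,\qquad A_1=\psi^kU,\qquad A_2=\psi^{-k}\,\overline U\,V .
$$
By (2.2) and (A2), every $F\in H^\infty(\Delta)$ satisfies
$$
\int FA_1\,dm=\ell F(\infty),\qquad \int FA_2\,dm=F(\infty)/\ell .
$$
Taking $F=w^{-j}$, $j\geq0$, shows that $A_1,A_2\in H^\infty(\Delta)$, with values $\ell$ and $1/\ell$ at infinity. Their product has the real boundary values $|U|^2V$. It is therefore constant, and equal to $1$.

It follows that $(w/\psi)^kA_1$ is invertible in $H^\infty(\Delta)$, is positive at infinity, and has boundary modulus $V^{-1/2}$. So it equals $1/S_v$, that is,
$$
U=w^{-k}/S_v .
$$
This does not depend on the subsequence.

**Step 4: proof of (b) and (c).** Define the function of the second kind
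$$
q_n(z)=\int\frac{\overline{p_n(\zeta)}}{z-\zeta}\,d\mu(\zeta)=\frac1{\lambda_nz^{n+1}}+\cdots,\qquad z\in\Omega .
$$
As in Saff [Sa] and Simanek [Si1], orthogonality gives
$$
Q(z)q_n(z)=\int\frac{Q(\zeta)\overline{p_n(\zeta)}}{z-\zeta}\,d\mu(\zeta)\qquad(\deg Q\le n). \tag{2.3}
$$
By Step 3 and the residue theorem in $\Delta$,
$$
\tilde p_{n-k}(z)\,q_n(z)\longrightarrow\int\frac{U(t)\,dm(t)}{z-\psi(t)}=\frac{\Phi'(z)}{\Phi(z)^{k+1}S_v(\Phi(z))} \tag{2.4}
$$
locally uniformly in $\Omega$. The case $v=1$, $k=0$ gives
$$
p_nq_n\,\Phi/\Phi'\to1 \tag{2.5}
$$
locally uniformly in $\Omega$, including at $\infty$ by the maximum principle. This proves the assertion about zeros. Dividing (2.4) by $p_nq_n$ gives the limits in (b) and (c). ∎

## 3. Proofs of Theorems 2 and 3(a)

From now on $N=n+1$.

**Proof of Theorem 2.** Put
$$
D_n(w)=\sqrt{N/\pi}\;w^Nq_n(\psi(w))=\sum_{j\ge0}d_jw^{-j}.
$$
Then $d_0=\sqrt{W_n}$, and (2.5) is the asserted formula.

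In $\Omega$, the function $q_n'/\pi$ is the Beurling transform of $\overline{p_n}1_G$. This transform is an isometry of $L^2(\mathbb C)$. By conformal invariance of the Dirichlet integral,
$$
\pi^2\ge\int_\Omega|q_n'|^2dA=\frac{\pi^2}{N}\sum_{j\geq0}(N+j)|d_j|^2 .
$$
Thus $\|D_n\|_{H^2}\le1$. In particular, $W_n\le1$ and $\|D_n-1\|_{H^2}^2\le2-2\sqrt{W_n}$. So $W_n\to1$ implies (C). The converse is evaluation at infinity. ∎

**Proof of Theorem 3(a).** The Faber polynomials $F_N(z)=\gamma^Nz^N+\cdots$ satisfy
$$
\frac{\psi'(w)}{(\psi(w)-z)^2}=\sum_{N\ge1}F_N'(z)\,w^{-N-1}\qquad(z\in K,\ |w|>1).
$$
Since $p_n/\lambda_n$ has least norm among monic polynomials of degree $n$, we have $\|F_N'\|^2_{L^2(G)}\ge\pi NW_n$. Parseval's identity gives
$$
1\ge\int\kappa(rt)\,dm(t)\ge(r^2-1)^2\sum_{N\ge1}N r^{-2N-2}\,W_{N-1}.
$$
The weights on the right sum to $1$, and each tends to $0$ as $r\downarrow1$. Hence $W_n\to1$ implies flatness. ∎

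## 4. An a priori estimate under (S)

In Sections 4–6, $n$ is large and $r=e^{1/N}$, unless stated otherwise. Constants $c,C>0$ depend only on $G$. Put $\mathbb H_\pm=\{\pm\operatorname{Re}\xi>0\}$.

### Rescaling

For $t\in\mathbb T$ define
$$
a(t)=\psi(rt),\qquad d(t)=\frac{rt\,\psi'(rt)}N,\qquad Z_t(\xi)=a(t)+(\xi-1)d(t).
$$
In the coordinate $\xi$, the domain and the conformal map become
$$
G_t=Z_t^{-1}(G),\qquad\psi_t(\xi)=Z_t^{-1}\big(\psi(te^{\xi/N})\big).
$$
The map $\psi_t$ is univalent in $\{\xi\in\mathbb H_+:|\operatorname{Im}\xi|<\pi N\}$, omits $G_t$, and satisfies $\psi_t(1)=\psi_t'(1)=1$. Also define
$$
f_t=\sqrt{\pi N}\,t^{-N}d(t)\;p_n\circ Z_t,\qquad g_t=\sqrt{N/\pi}\;t^N\,q_n\circ Z_t,
$$
$$
h(w)=\sqrt{\pi/N}\;w^{-n}\,p_n(\psi(w))\;r\psi'(rw).
$$
All these objects depend on $n$. The function $h$ belongs to $H^\infty(\Delta)$, and
$$
h(\infty)=r\,W_n^{-1/2}\ge1. \tag{4.1}
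$$
Direct substitution gives
$$
h(te^{\xi/N})=e^{-\xi}\,\psi_t'(\xi+1)\,f_t(\psi_t(\xi)),\qquad D_n(te^{\xi/N})=e^{\xi}g_t(\psi_t(\xi)), \tag{4.2}
$$
$$
g_t(\xi)=\frac1\pi\int_{G_t}\frac{\overline{f_t(u)}}{\xi-u}\,dA(u). \tag{4.3}
$$
In particular, with $\eta(t)=Z_t^{-1}(\psi(t))$, we have $h(t)=f_t(\eta(t))$ for a.e. $t$.

By Koebe's theorem, $\operatorname{dist}(a(t),K)\asymp|d(t)|$. Thus $d(t)\to0$ uniformly, and we may assume $|d(t)|\le1$. There is also an absolute constant $\beta$ such that
$$
|d(t')|+|a(t')-a(t)|\le C(1+N|t-t'|)^\beta\,|d(t)|. \tag{4.4}
$$
Indeed, $\psi(e^s)$ is univalent in $B(s_0,\operatorname{Re}s_0)$ whenever $0<\operatorname{Re}s_0\le\pi$. Apply the distortion theorem along a chain of $O(\log(2+N|t-t'|))$ such disks, each centre lying within half a radius of the previous one.

### Four lemmas

These lemmas hold for every bounded domain. Put $t_j=e^{2\pi ij/N}$, $a_j=a(t_j)$ and $\rho_j=|d(t_j)|$, for $1\le j\le N$. Let $I_j\subset\mathbb T$ be the arc of measure $1/N$ centred at $t_j$. The disks $B(a_j,\rho_j/4)$ are pairwise disjoint, by Koebe's one-quarter theorem applied to $\psi_{t_j}$ on $B(1,1)$.

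Let $\sigma$ be the sum of unit masses at $a_1,\dots,a_N$ and at the zeros of $p_n$, counted with multiplicity. Its total mass is less than $2N$. Define
$$
\Lambda_j=\max_{R\in\{1,2,4,\dots\}}R^{-3}\,\sigma\big(\overline B(a_j,R\rho_j)\big)\ge1,
$$
and let $\Lambda(t)=\Lambda_j$ on $I_j$. By (4.4), $f_t$ has at most $C\Lambda(t)R^3$ zeros in $|\xi|\le R$, for every $R\ge1$.

**Lemma 4.1.** *$m\{\Lambda>T\}\le CT^{-1/2}$ for $T\ge1$.*

*Proof.* Fix dyadic numbers $R,A\ge1$. Let $J$ be the set of $j$ such that $A\le\Lambda_j<2A$ and the maximum defining $\Lambda_j$ is attained at $R$. We bound the overlap of the disks $B_j=\overline B(a_j,R\rho_j)$, $j\in J$.

Suppose $B_i$ meets $B_j$, where $i,j\in J$ and $\rho_i\le\rho_j$. By (4.4), $\rho_j/\rho_i\le CN^\beta$. Again by (4.4), the disk $\overline B(a_i,\rho_j)$ then contains at least $c(\rho_j/\rho_i)^{1/\beta}$ of the points $a_k$. It lies in $\overline B(a_j,4R\rho_j)$, whose mass is at most $2A(4R)^3$. Hence
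$$
\rho_j/\rho_i\le(CAR^3)^\beta .
$$
So for the disks $B_j$ containing a given point, the numbers $\rho_j$ lie in $O(\log(2AR))$ dyadic ranges. Each range contributes $O(R^2)$ disks, because the $B(a_j,\rho_j/4)$ are disjoint. Therefore
$$
\#J\cdot AR^3\le\sum_{j\in J}\sigma(B_j)\le CNR^2\log(2AR).
$$
Summing over dyadic $R\geq1$ and dyadic $A>T/2$ gives $m\{\Lambda>T\}\le CT^{-1}\log(2T)$. ∎

Let $\delta_t(\xi)$ be the minimum of $1$ and the distance from $\xi$ to the zeros of $f_t$.

**Lemma 4.2.** *For $T\ge1$ and $0<\epsilon<1$,*
$$
m\{|\eta|>T\}\le CT^{-1/2},\qquad m\{t:\delta_t(\eta(t))<\epsilon\}\le C\epsilon^{1/20}.
$$

*Proof.* Let $\omega_j$ be harmonic measure in $\Omega$ at $a_j$. The Poisson kernel at $rt_j$ is at least $cN$ on $I_j$. So
$$
m(I_j\cap\psi^{-1}(E))\le C\omega_j(E)/N .
$$
The set $K$ is a continuum, and $\rho_j\asymp\operatorname{dist}(a_j,K)\le\operatorname{diam}K$. Beurling's projection estimate [GM, Chapter III] therefore gives, for every $z\in\mathbb C$,
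$$
\omega_j\big(\Gamma\setminus B(a_j,T\rho_j)\big)\le CT^{-1/2},\qquad\omega_j\big(B(z,\epsilon\rho_j)\big)\le C\epsilon^{1/2}.
$$
The first claim follows by (4.4) and summation over $j$.

Now suppose $t\in I_j$, $\Lambda_j\le T$, $|\eta(t)|\le T$ and $\delta_t(\eta(t))<\epsilon$. Then $\psi(t)$ is within $C\epsilon\rho_j$ of one of the at most $CT^4$ zeros of $p_n$ in $B(a_j,CT\rho_j)$. By Lemma 4.1 and the first claim, the second set in the lemma has measure at most $CT^{-1/2}+CT^4\epsilon^{1/2}$. Take $T=\epsilon^{-1/10}$. ∎

Put
$$
X=\int_{\mathbb T}\log^+|h|\,dm<\infty,\qquad Y(t)=\int_{B(1,1/8)}\big|\log|f_t|\big|\,dA,\qquad\Sigma=\Lambda+Y .
$$

**Lemma 4.3.** *We have $\int Y\,dm\le C(1+X)$. Moreover, for all $\xi\in\mathbb C$,*
$$
\log|f_t(\xi)|\le C\,\Sigma(t)(1+|\xi|)^4,\qquad
\left|\frac{f_t'(\xi)}{f_t(\xi)}\right|\le\frac{C\,\Sigma(t)(1+|\xi|)^4}{\delta_t(\xi)}. \tag{4.5}
$$

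*Proof.* By (4.1) and subharmonicity, $\int|\log|h(\rho t)||\,dm(t)\le2X$ for every $\rho>1$. By Koebe's theorems, $\psi_t(B(1,\frac12))\supset B(1,\frac18)$, and $|\psi_t'|\asymp1$ on $B(1,\frac12)\cup B(2,\frac12)$. So (4.2) gives
$$
Y(t)\le C+C\int_{B(1,1/2)}\big|\log|h(te^{\xi/N})|\big|\,dA(\xi).
$$
Integrating in $t$ proves the first claim.

Let $\xi_k$ be the zeros of $f_t$. The bound on their counting function gives $\sum_k(1+|\xi_k|)^{-4}\le C\Lambda(t)$. With $E(u)=(1-u)e^{u+u^2/2+u^3/3}$, write
$$
f_t(\xi)=e^{Q(\xi)}\prod_{|\xi_k|\le1}(\xi-\xi_k)\prod_{|\xi_k|>1}E(\xi/\xi_k),\qquad\deg Q\le3 .
$$
The factor $e_k$ belonging to $\xi_k$ satisfies
$$
\log|e_k(\xi)|\le C\frac{(1+|\xi|)^4}{(1+|\xi_k|)^4},\qquad
\left|\frac{e_k'(\xi)}{e_k(\xi)}\right|\le\frac{C}{\delta_t(\xi)}\frac{(1+|\xi|)^4}{(1+|\xi_k|)^4},
$$
$$
\int_{B(1,1/8)}\big|\log|e_k|\big|\,dA\le\frac C{(1+|\xi_k|)^4}.
$$
For $|\xi_k|\le1$ these bounds are immediate. For $|\xi_k|>1$ they follow from $\log|E(u)|\le C|u|^4$, from $|\log E(u)|\le C|u|^4$ for $|u|\le\frac12$, and from $e_k'/e_k=\xi^3/(\xi_k^3(\xi-\xi_k))$.

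The third bound shows that $\|\operatorname{Re}Q\|_{L^1(B(1,1/8))}\le C\Sigma(t)$. Norms on a finite-dimensional space are equivalent, so $|\operatorname{Re}Q(\xi)|+|Q'(\xi)|\le C\Sigma(t)(1+|\xi|)^3$. Summing the first two bounds over $k$ gives (4.5). ∎

Finally put
$$
M(t)=\sup_{R\ge1}R^{-2}\int_{G_t\cap B(0,R)}|f_t|\,dA .
$$

**Lemma 4.4.** *$\int M^2dm\le C$.*

*Proof.* Let $\mathcal M$ be the planar Hardy–Littlewood maximal function of $p_n1_G$. Then $\|\mathcal M\|_{L^2(\mathbb C)}\le C$. For $1\le x\le2$ and $w=te^{x/N}$, the distortion theorem gives $|\psi_t(x)|\le C$ and $|d(t)|\asymp|\psi'(w)|/N$. Hence
$$
M(t)^2\le CN|d(t)|^2\mathcal M(\psi(w))^2\le CN^{-1}|\psi'(w)|^2\mathcal M(\psi(w))^2 .
$$
Integrate in $t$ and $x$. Since $N^{-1}dm(t)\,dx\asymp dA(w)$ and $\psi$ is injective, the result is at most $C\int\mathcal M^2dA$. ∎

### Uniform integrability

**Proposition 4.5.** *If* (S) *holds, then the functions $\log^+|h|$, indexed by $n$, are uniformly integrable on $\mathbb T$. In particular, $X\le C$.*

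*Proof.* Put $L(t)=C_1\Sigma(t)(1+|\eta|)^4/\delta_t(\eta)$, where $\eta=\eta(t)$ and $C_1$ is a large constant. By (4.5), $|f_t'/f_t|\le L$ on $B(\eta,1/L)$. So $|f_t|\ge|h(t)|/e$ on that disk.

By the definition of $\tau$, the part of the disk in $G_t$ has area at least $\pi\tau(\psi(t))L^{-2}$. Taking $R=1+|\eta|$ in the definition of $M$ gives $M\ge\tau(\psi(t))\,|h(t)|\,L^{-3}$. Therefore
$$
\log^+|h|\le\log^+M+3\log L+\log\frac1{\tau\circ\psi}\qquad\text{a.e. on }\mathbb T. \tag{4.6}
$$
Integrate, using (S), Lemmas 4.1–4.4 and Jensen's inequality:
$$
X\le C+3\int\log(1+Y)\,dm\le C+3\log(1+X).
$$
Thus $X\le C$, and so $\int Y\,dm\le C$.

The lemmas now show that $\log^+M$ and $\log L$ are bounded in $L^2(m)$, uniformly in $n$. The last term of (4.6) is a fixed integrable function. This proves uniform integrability. ∎

**Proof of Theorem 3(b).** By (4.1), $-\frac12\log W_n\le\log h(\infty)\le X\le C$. So $\inf W_n>0$.

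The $D_n$ form a normal family, and no limit function vanishes at infinity. By (2.5), a given compact subset of $\Delta$ contains no zero of $D_n$ for large $n$. By Hurwitz's theorem, every limit function is zero-free. Hence $|D_n|\asymp1$ on compact sets for large $n$, and Theorem 2 finishes the proof. ∎

## 5. Flatness implies Carleman's formula

We show that, on most of a circle close to $\mathbb T$, the modulus $|h|$ is at most $|D_n|$ plus a small error. The proof passes to scaling limits and identifies them as entire functions. This general device is familiar from Lubinsky's work on universality [Lu].

**Lemma 5.1.** *Let $G$ be flat. Suppose that $E_n\subset\mathbb T$ and $m(E_n)\ge c_0>0$ along a sequence of indices $n\to\infty$. Then there are $t=t(n)\in E_n$ such that*
$$
\psi_t\to\mathrm{id}\ \text{ locally uniformly in }\mathbb H_+,\qquad1_{G_t}\to1_{\mathbb H_-}\ \text{ in }L^1_{\rm loc}(\mathbb C).
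$$

*Proof.* Let $d\nu=\frac4\pi|\xi-1|^{-4}dA$. A change of variables gives $\kappa(rt)=(1+o(1))\nu(G_t)$, uniformly in $t$.

Suppose that $\kappa(rt)\to1$ along some sequence $t=t(n)$. The maps $\psi_t$ form a normal family. Pass to a subsequence converging to a univalent map $\phi$ on $\mathbb H_+$, and put $\mathcal U=\phi(\mathbb H_+)$.

The set $G_t$ omits $B(1,\frac14)$, and it eventually omits each compact subset of $\mathcal U$. Hence $\nu(G_t\cap\mathcal U)\to0$. The area theorem, applied to
$$
\frac1{\phi\left(\frac{w+1}{w-1}\right)-1}=\frac w2+\cdots,
$$
gives $\nu(\mathbb C\setminus\mathcal U)\le1$, with equality only if $\phi$ is a Möbius map. Since $\nu(G_t)\to1$, we conclude that
$$
\phi\text{ is Möbius},\qquad1_{G_t}\to1_{\mathbb C\setminus\mathcal U}\ \text{ in }L^1_{\rm loc}. \tag{5.1}
$$

Next we show that $\psi_t''(1)\to0$ in $L^2(dm(t))$. We have $|\psi_t''(1)|\le4$, and
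$$
(\psi_t''/\psi_t')(1+iy)=\psi''_{te^{iy/N}}(1).
$$
For each fixed $R$, rotation invariance therefore gives
$$
\int|\psi_t''(1)|^2dm(t)=\int\left[\frac1{2R}\int_{-R}^R\left|\frac{\psi_t''}{\psi_t'}(1+iy)\right|^2dy\right]dm(t). \tag{5.2}
$$
A Möbius map $\phi$ holomorphic in $\mathbb H_+$ has either $\phi''=0$, or $\phi''/\phi'=-2/(\xi-\xi_0)$ with $\operatorname{Re}\xi_0\le0$. For such a map the bracket is at most $2\pi/R$.

By (5.1) and compactness, the bracket is at most $7/R$ whenever $n$ is large enough and $\kappa(rt)$ is close enough to $1$. It is always at most $16$. Flatness gives $\kappa(rt)\to1$ in measure. So the upper limit of (5.2) is at most $7/R$. Since $R$ is arbitrary, the limit is $0$.

We can thus choose $t(n)\in E_n$ with $\kappa(rt)\to1$ and $\psi_t''(1)\to0$. Every subsequential limit $\phi$ is then a Möbius map with $\phi(1)=\phi'(1)=1$ and $\phi''(1)=0$, so it is the identity. Now apply (5.1). ∎

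**Lemma 5.2.** *Let $f$ be entire of order at most $4$, with*
$$
\int_{\mathbb H_-\cap B(0,R)}|f|\,dA\le TR^2\qquad(R\ge1).
$$
*Let $g$ be holomorphic in $\mathbb H_+$, with*
$$
g''(\xi)=\frac2\pi\int_{\mathbb H_-}\frac{\overline{f(u)}}{(\xi-u)^3}\,dA(u). \tag{5.3}
$$
*Suppose that $e^{-\xi}f$ and $e^\xi g$ are bounded in every sector $|\arg\xi|\le\theta<\pi/2$. Then*
$$
f=Ae^\xi+b,\qquad g=\overline Ae^{-\xi},
$$
*for constants $A$ and $b$ with $|b|\le T$.*

*Proof.* If $F$ is holomorphic in $\mathbb H_-$ and $\int_{\mathbb H_-}|F|(1+|u|)^{-2}dA<\infty$, then
$$
F(z)=\frac1\pi\int_{\mathbb H_-}\frac{F(u)}{(z+\bar u)^2}\,dA(u),\qquad z\in\mathbb H_- .
$$
This is the area mean value property for $F(u)(u+\bar z)^2$ in the disk coordinate $(u-z)/(u+\bar z)$.

Apply this to $F(u)=f(u)/(1-\epsilon u)$, differentiate in $z$, and let $\epsilon\downarrow0$. Dominated convergence applies because $\int_{\mathbb H_-}|f|(1+|u|)^{-3}dA<\infty$. Comparison with (5.3) gives
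$$
g''(\xi)=\overline{f'(-\bar\xi)},\qquad\xi\in\mathbb H_+ .
$$

The entire function $H(\xi)=e^{-\xi}f'(\xi)$ has order at most $4$. It satisfies $\overline{H(-\bar\xi)}=e^\xi g''(\xi)$ on $\mathbb H_+$. By the sector bounds and Cauchy's estimates, $H$ is bounded outside the two sectors of opening $\pi/8$ around the imaginary half-axes. By the Phragmén–Lindelöf principle it is bounded inside them too. So $H$ is a constant $A$.

Hence $f=Ae^\xi+b$ and $g=\overline Ae^{-\xi}+c_1+c_2\xi$. Since $e^\xi g$ is bounded on the positive axis, $c_1=c_2=0$. Letting $R\to\infty$ in the integral bound for $f$ gives $\pi|b|/2\le T$. ∎

**Proof of Theorem 3(c).** Necessity is part (a). Assume that $G$ is flat and satisfies (S).

Let $u^*$ be the Hardy–Littlewood maximal function on $\mathbb T$ of $\log^+|h|+|D_n|$. Put
$$
E_{n,T}=\{t:\ \Sigma(t)\le T,\ M(t)\le T,\ u^*(t)\le T\}.
$$
By Section 4 and the weak type inequality, $m(\mathbb T\setminus E_{n,T})\le CT^{-1/2}$.

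*Claim.* For fixed $T\ge1$ and $x,\epsilon>0$,
$$
m\big\{t\in E_{n,T}:\ |h(te^{x/N})|>|D_n(te^{x/N})|+Te^{-x}+\epsilon\big\}\to0. \tag{5.4}
$$

Suppose not. Along a subsequence, choose $t=t(n)$ in these sets as in Lemma 5.1.

By (4.5), we may assume that $f_t\to f$ locally uniformly in $\mathbb C$, where $f$ is entire of order at most $4$. Since $M(t)\le T$, the function $f$ satisfies the integral bound of Lemma 5.2.

The functions $\log^+|h|$ and $|D_n|$ are majorized in $\Delta$ by their Poisson integrals. In each Stolz angle at $t$ they are therefore at most a constant times $u^*(t)\le T$, where the constant depends only on the aperture. By (4.2) and $\psi_t\to\mathrm{id}$, we may assume that $g_t\to g$ locally uniformly in $\mathbb H_+$. Then
$$
h(te^{\xi/N})\to e^{-\xi}f(\xi),\qquad D_n(te^{\xi/N})\to e^\xi g(\xi),
$$
and both limits are bounded in every sector $|\arg\xi|\le\theta<\pi/2$.

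Differentiate (4.3) twice, at a fixed $\xi\in\mathbb H_+$. For large $n$, the set $G_t$ omits a fixed neighbourhood of $\xi$. For large $R$, the part of the integral over $|u|>R$ is $O(T/R)$, because $M(t)\le T$. The part over $|u|\le R$ converges, because $1_{G_t}\to1_{\mathbb H_-}$ in $L^1_{\rm loc}$. So (5.3) holds.

Lemma 5.2 now gives
$$
h(te^{x/N})\to A+be^{-x},\qquad D_n(te^{x/N})\to\overline A,\qquad|b|\le T .
$$
This contradicts the choice of $t$ and proves the claim.

Now fix $\epsilon>0$. For $E\subset\mathbb T$, $\rho>1$ and $s>0$, Poisson majorization gives
$$
\int_E\log^+|h(\rho t)|\,dm\le s\,m(E)+\int_{\mathbb T}(\log^+|h|-s)^+\,dm .
$$
By Proposition 4.5 there is $\delta\in(0,\epsilon)$, independent of $n$ and $\rho$, such that the left side is at most $\epsilon$ whenever $m(E)\le\delta$.

Choose $T$ so that $m(\mathbb T\setminus E_{n,T})\le\delta/2$. Then choose $x$ so that $Te^{-x}\le\epsilon$. By (5.4), for large $n$ we have $|h|\le|D_n|+2\epsilon$ on the circle $|w|=e^{x/N}$, outside a set of measure at most $\delta$. Using $\log y\le y-1$ and $\|D_n\|_{H^2}\le1$, we obtain
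$$
0\le-\tfrac12\log W_n\le\int\log|h(te^{x/N})|\,dm(t)\le\big(1+2\epsilon-(1-\delta)\big)+\epsilon\le4\epsilon .
$$
Thus $W_n\to1$, and (C) follows from Theorem 2. ∎

## 6. Proof of Theorem 4

### (a) Rectifiable boundaries

We first show that every Jordan domain with rectifiable boundary is flat. By the theorems of F. and M. Riesz [Po, Chapter 6], for a.e. $t$ the radial limit $\psi'(t)$ exists and is nonzero, and $\theta\mapsto\psi(te^{i\theta})$ has derivative $it\psi'(t)$ at $0$.

For such $t$, use the coordinate
$$
\xi=\frac{z-\psi(t)}{(r-1)\,t\psi'(t)},
$$
and let $r\downarrow1$ continuously. The point $\psi(rt)$ tends to $\xi=1$. Since $\psi|_{\mathbb T}$ is a homeomorphism, the rescaled curve converges locally to the imaginary axis, and its winding numbers about $1$ and $-1$ eventually differ by one. So the rescaled domain eventually contains each compact subset of $\mathbb H_-$. By Fatou's lemma,
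$$
\liminf_{r\downarrow1}\kappa(rt)\ge\frac4\pi\int_{\mathbb H_-}|\xi-1|^{-4}dA=1 .
$$
Since $\kappa\le1$, the domain is flat. Theorem 3(c) gives (C) whenever (S) holds.

Quasidisks satisfy (S). Now let $\Gamma$ consist of finitely many regular analytic arcs, each analytic up to its endpoints. Two arcs forming a cusp have finite order of contact, since otherwise they would coincide.

Let $\zeta\in\Gamma$ be at distance $x$ from the set of endpoints. For a fixed $k$, the disk $B(\zeta,cx^k)$ then meets only one arc. Hence $\tau(\zeta)\ge c'x^{2k}$. Finally, $\log|\zeta-z|$ is $\omega$-integrable for every $z$, so (S) holds.

### (b) The snowflake

The snowflake is a quasidisk, so $\inf W_n>0$ by Theorem 3(b). Every disk $B(\zeta,s)$ with $\zeta\in\Gamma$ and $s\le1$ has two properties:

* it meets both $G$ and $\Omega$ in area at least $cs^2$;
* by self-similarity, it contains three points of $\Gamma$ forming an equilateral triangle of side at least $cs$.

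Suppose $G$ were flat. Lemma 5.1 would give rescalings with $1_{G_t}\to1_{\mathbb H_-}$ in $L^1_{\rm loc}$. Then $\partial G_t$ meets $B(0,2)$. By the first property, $\partial G_t\cap B(0,3)$ lies within $o(1)$ of the imaginary axis. This contradicts the second property. So $G$ is not flat, and (C) fails by Theorem 3(a).

### (c) Exponential cusps

The boundary of $G_\alpha$ is a rectifiable Jordan curve.

**The case $\alpha<1/2$.** Let $\zeta=x\pm i\exp(-x^{-\alpha})$ with $x$ small. The domain contains a quarter disk with vertex $\zeta$ and radius $\exp(-x^{-\alpha})$. Thus $\log(1/\tau(\zeta))\le C|\zeta|^{-\alpha}$. Away from $0$, the function $\tau$ is bounded below. Beurling's estimate $\omega(B(0,s))\le C\sqrt s$ now gives (S), and part (a) applies.

**The case $\alpha\ge1/2$.** In $G_\alpha$ we have $|y|\le\exp(-x^{-1/2})\le x$, and so $|1-z/2|^2\le e^{-x/2}$. For $Q(z)=(1-z/2)^k$ this gives
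$$
\|Q\|^2_{L^2(G_\alpha)}\le2\int_0^1\exp\!\big(-kx/2-x^{-1/2}\big)\,dx\le2e^{-k^{1/3}}.
$$
Also $|Q(z)|\ge e^{-k|z|}$ for $|z|\le1$. The distortion theorem gives $\operatorname{dist}(a(t),K)\ge cN^{-2}$. So by (2.3) and Cauchy–Schwarz,
$$
|D_n(rt)|\le CN^{5/2}\exp\!\big(k|a(t)|-\tfrac12k^{1/3}\big)\qquad(k\le n,\ |a(t)|\le1). \tag{6.1}
$$

Let $\psi(t_*)=0$. At $0$ the domain $\Omega$ has a Dini-smooth corner of opening $2\pi$. Hence $|\psi(w)|\le C|w-t_*|^2$ near $t_*$ [Po, Theorem 3.9].

Suppose $\theta=|t-t_*|$ lies in $[N^{-1/4},N^{-1/8}]$. Then $|a(t)|\le C_0\theta^2$. Take $k=\lfloor(4C_0\theta^2)^{-3/2}\rfloor$. For large $n$ we have $k\le n$ and $k|a(t)|\le k^{1/3}/4$. Since $1/\theta\geq N^{1/8}$, (6.1) gives
$$
|D_n(rt)|\le e^{-c/\theta}.
$$
On the rest of the circle we use $\int\log^+|D_n(rt)|\,dm\le1$. By subharmonicity,
$$
\tfrac12\log W_n\le\int\log|D_n(rt)|\,dm(t)\le1-c\int_{N^{-1/4}}^{N^{-1/8}}\frac{d\theta}\theta=1-\frac c8\log N .
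$$
Hence $W_n=O(n^{-c'})$ for some $c'>0$. ∎

## References

[BS] B. Beckermann, N. Stylianopoulos, *Bergman orthogonal polynomials and the Grunsky matrix*, Constr. Approx. 47 (2018); arXiv:1606.00553.

[Ca] T. Carleman, *Über die Approximation analytischer Funktionen durch lineare Aggregate von vorgegebenen Potenzen*, Ark. Mat. Astr. Fys. 17 (1923).

[Ga] T. W. Gamelin, *Uniform Algebras*, Prentice-Hall, 1969.

[GM] J. B. Garnett, D. E. Marshall, *Harmonic Measure*, Cambridge University Press, 2005.

[HW] H. Hedenmalm, A. Wennman, *Riemann–Hilbert hierarchies for hard edge planar orthogonal polynomials*, Amer. J. Math. 146 (2024).

[Hü] L. A. Hübner, *Asymptotics of weighted Bergman polynomials under finite regularity*, arXiv:2610.24693.

[Lu] D. S. Lubinsky, *Universality limits in the bulk for arbitrary measures on compact sets*, J. Anal. Math. 106 (2008).

[MD] E. Miña-Díaz, *On the leading coefficient of polynomials orthogonal over domains with corners*, Numer. Algorithms 70 (2015).

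[MW] E. Miña-Díaz, A. Wennman, *Asymptotics of Bergman polynomials for domains with reflection-invariant corners*, arXiv:2404.09335.

[Po] Ch. Pommerenke, *Boundary Behaviour of Conformal Maps*, Springer, 1992.

[Sa] E. B. Saff, *Remarks on relative asymptotics for general orthogonal polynomials*, Contemp. Math. 507 (2010).

[SS] E. B. Saff, N. Stylianopoulos, *Asymptotics for Hessenberg matrices for the Bergman shift operator on Jordan regions*, arXiv:1205.4183.

[Si1] B. Simanek, *A new approach to ratio asymptotics for orthogonal polynomials*, arXiv:1111.6348.

[Si2] B. Simanek, *Ratio asymptotics, Hessenberg matrices, and weak asymptotic measures*, arXiv:1303.4813.

[St] N. Stylianopoulos, *Strong asymptotics for Bergman polynomials over domains with corners*, arXiv:0910.1788; expanded version in Constr. Approx. 38 (2013), 59–100.

[Su] P. K. Suetin, *Polynomials Orthogonal over a Region and Bieberbach Polynomials*, American Mathematical Society, 1974.
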